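\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bH}{{\mathbb H}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\ve}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\rot}{\mathrm{rot}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newenvironment{proof}{\noindent {\bf Proof.}}{\hfill $\Box$\par\medskip}
\newenvironment{proofof}[1]{\noindent {\bf Proof of #1.}}{\hfill $\Box$\par\medskip}

\title{Resolution of saddles and exponential mixing for Reeb flows on simply connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

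\maketitle

\begin{abstract}
We show that a Reeb flow on a closed simply connected manifold can mix its contact volume exponentially fast. The examples are real-analytic and live on the connected sum of any odd number $k\geq 3$ of copies of $S^2\times S^3$. The main step is an exact normal form for the geodesic flow of a hyperbolic orbifold near its singular orbits, in which the contact form extends across a resolution of the singularities.
\end{abstract}

\section{Introduction}

The Reeb flow of a contact form $\alpha$ on a closed manifold of dimension $2n-1$ preserves the volume $\alpha\wedge(d\alpha)^{n-1}$. Geodesic flows are the basic examples. Exponential decay of correlations for this volume was proved in \cite{Moore,Ratner} for geodesic flows in constant negative curvature, in \cite{Dolg} for negatively curved surfaces, and in \cite{Liv} for all $C^4$ contact Anosov flows. As far as we know, no Reeb flow on a closed manifold has been shown to have this property unless it is Anosov, and all known Anosov flows live on manifolds with infinite fundamental group. In codimension one this group must grow exponentially \cite{PT}. Whether a simply connected manifold can carry an Anosov flow is an old open problem. This leads to the following question.
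\begin{quote}
{\em Does exponential mixing of a Reeb flow force the fundamental group to be infinite?}
\end{quote}

The question belongs to the contact version of the realisation problem for exponential mixing. Without a contact form, every closed manifold of dimension at least two carries a volume preserving Bernoulli diffeomorphism with nonzero exponents \cite{DP}. The conjecture that exponential mixing can be realised on every closed manifold of dimension at least three is recorded in \cite{Oun}. A smooth exponentially mixing volume preserving flow on the three-torus was recently constructed in \cite{JZ}. That construction uses equilibria, which a Reeb flow cannot have. Ergodic Reeb flows with finite fundamental group are known, namely geodesic flows of suitable metrics on $S^2$ \cite{Donnay} and on $S^3$ \cite{KB}, but these works give no rate of mixing.

In this paper we answer the question in the negative. We construct real-analytic Reeb flows on closed simply connected five-manifolds which are exponentially mixing of all orders. They are not Anosov, although all their invariant measures are hyperbolic and the volume is their unique measure of maximal entropy.

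We start from the geodesic flow of a hyperbolic orbifold whose group is generated by rotations. Its phase space is simply connected, but is singular along the orbits that run in the rotation axes. Transversally to such an orbit we bring the flow to the form of a complex saddle $(z,w)\mapsto(e^tz,e^{-t}w)$, taken modulo a cyclic group. In these coordinates the contact form involves only the first integral $zw$ and the form $w\,dz$. Both extend to the minimal resolution of the quotient singularity, where the singular saddle turns into a chain of ordinary saddles. The resolution adds a set of zero volume and requires no time change, so that mixing can be transferred from the geodesic flow.

Resolving a finite quotient of a homogeneous system is the classical Kummer construction; see \cite{CD} for its dynamics on complex surfaces and \cite{KL} for related blow-ups of lattice actions. It was used in \cite{GORH} to obtain partially hyperbolic diffeomorphisms of simply connected manifolds. The idea of making simply connected manifolds by resolving bundles over hyperbolic orbifolds, knot orbifolds among them, is due to Fine and Panov \cite{FP}, who constructed complex and symplectic structures in this way. A general theorem on transferring exponential mixing through singular conjugacies is proved in \cite{JZ}; we include the short argument needed here. Our contribution is the resolution of the contact form together with its flow, and the identification of the resulting manifolds.

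\subsection{Set-up}\label{sec:setup}

For $\eta\in(0,1]$, let $\|v\|_{C^\eta}$ be the sum of the supremum norm and the $\eta$-H\"older constant of $v$. For $\eta=1$ we write $\|v\|_{\Lip}$.

\begin{definition}\label{def:mix}
A flow $\Phi^t$ on a closed manifold, preserving a probability measure $\mu$, is {\em exponentially mixing of all orders} if for every $r\geq2$ and $\eta\in(0,1]$ there are $C,c>0$ such that
\begin{equation}\label{eq:mix}
\Big|\int\prod_{i=1}^r v_i\circ\Phi^{t_i}\,d\mu-\prod_{i=1}^r\int v_i\,d\mu\Big|
\leq Ce^{-c\min_{i\neq j}|t_i-t_j|}\prod_{i=1}^r\|v_i\|_{C^\eta}
\end{equation}
for all $t_i\in\R$ and all $\eta$-H\"older functions $v_i$.
\end{definition}

For a Reeb flow, $\mu$ always denotes the normalised contact volume.

Let $n\geq3$. Let $S\bH^n$ be the unit tangent bundle of hyperbolic space, with geodesic flow $g^t$ and canonical contact form $\alpha$. A {\em rotation} is an isometry of $\bH^n$ whose fixed set is a totally geodesic subspace of codimension two, called its {\em axis}.

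\begin{definition}\label{def:adm}
A discrete cocompact group $\Gamma$ of orientation preserving isometries of $\bH^n$ is {\em admissible} if, for each $v\in S\bH^n$, the nontrivial elements of $\Gamma$ that fix $v$ are rotations with a common axis.
\end{definition}

\begin{remark}\label{rem:three}
For $n=3$ every such $\Gamma$ is admissible, since an orientation preserving isometry that fixes $v$ rotates about the geodesic through $v$.
\end{remark}

By an axis of $\Gamma$ we mean the axis of a rotation in $\Gamma$. Given an axis $L$, let $\Gamma_L$ be its stabiliser in $\Gamma$. Let $C_L\subset\Gamma_L$ be the finite cyclic group generated by the rotations about $L$, and let $m_L\geq2$ be its order. The unit vectors tangent to $L$ form a flow-invariant submanifold $Z_L\subset S\bH^n$ of codimension four.

If $\Gamma$ is admissible, the sets $Z_L$ are pairwise disjoint, each vector in $Z_L$ has stabiliser $C_L$, and all other vectors have trivial stabiliser. We put
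$$
\cO=\Gamma\backslash S\bH^n,\qquad \Sigma=\Gamma\backslash\bigcup_L Z_L .
$$
Then $\cO$ is compact, and $\cO\setminus\Sigma$ is a real-analytic manifold with contact form $\alpha$. The normal subgroup of $\Gamma$ generated by its rotations is denoted by $\Gamma_\rot$.

\subsection{Main results}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $k\geq3$ be odd. The connected sum $\#_k(S^2\times S^3)$ carries a real-analytic contact form whose Reeb flow is exponentially mixing of all orders.
\end{theorem}

This comes from a construction that applies to every admissible group.

\begin{theorem}\label{thm:res}
Let $\Gamma$ be admissible. There are a closed connected real-analytic manifold $N$ of dimension $2n-1$, a real-analytic contact form $\hat\alpha$ on $N$ with Reeb flow $\Phi^t$, and a continuous surjection $\Pi:N\to\cO$, such that:
\begin{itemize}
\item[(i)] the set $E=\Pi^{-1}(\Sigma)$ is a finite union of closed submanifolds of codimension two, and $\Pi:N\setminus E\to\cO\setminus\Sigma$ is a real-analytic diffeomorphism with $\Pi^*\alpha=\hat\alpha$;
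\item[(ii)] $\Pi\circ\Phi^t=g^t\circ\Pi$ for all $t$;
\item[(iii)] $\pi_1(N)\cong\Gamma/\Gamma_\rot$.
\end{itemize}
\end{theorem}

The next two theorems concern the flow constructed in the proof of Theorem~\ref{thm:res}. We assume from now on that $\Gamma$ contains a rotation, since otherwise $N=\cO$ and nothing has been changed.

\begin{theorem}\label{thm:mix}
The flow $\Phi^t$ is exponentially mixing of all orders.
\end{theorem}

\begin{theorem}\label{thm:entropy}
Every ergodic invariant probability measure of $\Phi^t$ has $2n-2$ Lyapunov exponents of absolute value at least $1$. The topological entropy is $n-1$, and $\mu$ is the unique measure of maximal entropy. The flow is not Anosov.
\end{theorem}

\begin{cor}\label{cor}
\begin{itemize}
\item[(i)] The fundamental group of every closed connected orientable three-manifold is the fundamental group of a closed five-manifold with a real-analytic Reeb flow that is exponentially mixing of all orders.
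\item[(ii)] Flows as in Theorems~\ref{thm:mix} and \ref{thm:entropy} exist in every odd dimension $\geq5$.
\end{itemize}
\end{cor}

\begin{remark}
Part (i) includes all finite cyclic groups, $\Z$, $\Z^3$ and the integer Heisenberg group. Part (ii) should be compared with the rigidity theorems for contact Anosov flows whose volume has maximal entropy \cite{Foulon} (in dimension three) or whose hyperbolic splitting is smooth \cite{BFL}. In our examples the volume has maximal entropy and the splitting is analytic on $N\setminus E$, and yet the flow is not Anosov.
\end{remark}

\begin{remark}
We obtain simply connected examples only in dimension five, and we do not prescribe the contact structure. The results do not decide whether a sphere carries an exponentially mixing Reeb flow, or whether a simply connected manifold carries an Anosov flow.
\end{remark}

\subsection{Known results and the hypotheses for mixing}\label{sec:known}

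By Selberg's lemma, $\Gamma$ has a torsion-free normal subgroup $\Gamma_0$ of finite index. Let $M_0=\Gamma_0\backslash S\bH^n$, with Liouville probability measure $\mu_0$. We use the following facts.

\begin{itemize}
\item[(K1)] The geodesic flow on $(M_0,\mu_0)$ satisfies \eqref{eq:mix} for Lipschitz functions and every $r\geq 2$. See \cite{Moore} for $r=2$ and \cite{BEG} for all $r$. (The estimate in \cite{BEG} is for Sobolev norms of high order; the Lipschitz version follows by mollifying, with a smaller $c$.)
\item[(K2)] The measure $\mu_0$ has entropy $n-1$ and is the unique measure of maximal entropy on $M_0$; see \cite[Chapter 20]{KH}.
\item[(K3)] A closed simply connected smooth five-manifold with $w_2=0$ and $H_2\cong\Z^k$ is diffeomorphic to $\#_k(S^2\times S^3)$ \cite{Smale}.
\item[(K4)] Write $(P,K,m)$ for the orbifold with underlying three-manifold $P$ and cone angle $2\pi/m$ along a knot $K$. For each $m\geq2$ there is a knot $K$ such that $(S^3,K,m)$ is hyperbolic. One can take the figure-eight knot for $m\geq4$ \cite{HKM}, any other hyperbolic knot for $m=3$ \cite{BP}, and the knot $8_{18}$ for $m=2$ \cite{VM}.
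\item[(K5)] Every closed connected orientable three-manifold $P$ contains a knot $K$ with hyperbolic complement \cite{Myers}. By Thurston's Dehn filling theorem, $(P,K,m)$ is then hyperbolic for all large $m$; see \cite[Appendix B]{BP}.
\end{itemize}

Let $\Sigma_0\subset M_0$ be the preimage of $\Sigma$. Composing the projection $M_0\to\cO$ with $\Pi^{-1}$ gives a finite covering
$$
\theta:M_0\setminus\Sigma_0\to N\setminus E.
$$
In Section~\ref{sec:est} we find a Lipschitz function $\rho:M_0\to[0,1]$ with zero set $\Sigma_0$, and constants $C>0$ and $\kappa\geq1$, such that:
\begin{itemize}
\item[(H1)] $\theta\circ g^t=\Phi^t\circ\theta$ and $\theta_*\mu_0=\mu$;
\item[(H2)] $\mu_0(\rho\leq\delta)\leq C\delta^4$ for all $\delta>0$;
\item[(H3)] $\|D\theta\|\leq C\rho^{-\kappa}$ on $M_0\setminus\Sigma_0$.
\end{itemize}

\subsection{Proofs of Theorems~\ref{thm:mix} and \ref{thm:main} and of Corollary~\ref{cor}}

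Theorem~\ref{thm:res} is proved in Section~\ref{sec:res}, and Theorem~\ref{thm:entropy} in Section~\ref{sec:est}. Section~\ref{sec:top} identifies $N$ for knot orbifolds. Here we deduce the other statements. The letter $C$ denotes constants whose value may change.
\medskip

\begin{proofof}{Theorem~\ref{thm:mix}}
Fix $r$ and put $T=\min_{i\neq j}|t_i-t_j|$. Suppose first that $\|v_i\|_{\Lip}\leq1$. For $\delta\in(0,1]$ let
$$
\chi_\delta=\min\{1,\max\{0,\rho/\delta-1\}\},\qquad u_i=\chi_\delta\cdot(v_i\circ\theta),
$$
with $u_i=0$ on $\Sigma_0$. The function $u_i$ vanishes where $\rho\leq\delta$. By (H3), its local Lipschitz constant is everywhere at most $C(\delta^{-1}+\delta^{-\kappa})$. Since $M_0$ is a length space, $\|u_i\|_{\Lip}\leq C\delta^{-\kappa}$.

By (H2), $u_i$ and $v_i\circ\theta$ agree outside a set of measure $C\delta^4$, and both are bounded by $1$. Using (H1), the invariance of $\mu_0$ and (K1), we bound the left side of \eqref{eq:mix} by
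$$
C\big(\delta^4+e^{-cT}\delta^{-r\kappa}\big).
$$
The choice $\delta=e^{-cT/(4+r\kappa)}$ gives \eqref{eq:mix} for $\eta=1$, with exponent $c'=4c/(4+r\kappa)$.

If $\|v_i\|_{C^\eta}\leq1$ and $s\in(0,1]$, mollifying gives $v_i'$ with $|v_i-v_i'|\leq Cs^\eta$ and $\|v_i'\|_{\Lip}\leq Cs^{-1}$. The left side of \eqref{eq:mix} is then at most $C(s^\eta+e^{-c'T}s^{-r})$, and we take $s=e^{-c'T/(\eta+r)}$.
\end{proofof}

\begin{proofof}{Theorem~\ref{thm:main} and Corollary~\ref{cor}(i)}
Let $(P,K,m)=\Gamma\backslash\bH^3$ be a hyperbolic orbifold as in (K4) or (K5). The group $\Gamma$ is admissible by Remark~\ref{rem:three}. It is the quotient of $\pi_1(P\setminus K)$ by the normal closure of the $m$-th power of a meridian, and its rotations are the conjugates of the nontrivial powers of that meridian. Hence $\Gamma/\Gamma_\rot\cong\pi_1(P)$.

Theorems~\ref{thm:res} and \ref{thm:mix} now give Corollary~\ref{cor}(i). For $P=S^3$, Proposition~\ref{prop:top} shows that $N$ is diffeomorphic to $\#_{2m-1}(S^2\times S^3)$. By (K4), every $m\geq2$ occurs.
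\end{proofof}

\begin{proofof}{Corollary~\ref{cor}(ii)}
We need an admissible group with a rotation for each $n\geq3$. Let $f=-\sqrt2x_0^2+x_1^2+\dots+x_n^2$. The matrices in the identity component of $SO(f)$ with entries in $\Z[\sqrt2]$ form a cocompact lattice, see \cite{WM}. It contains the rotation $\tau=\mathrm{diag}(1,\dots,1,-1,-1)$. Take a prime $\ell>2n+2$, let $\Gamma_0$ be the principal congruence subgroup of level $\ell$, and let $\Gamma=\Gamma_0\cup\Gamma_0\tau$.

The group $\Gamma_0$ is torsion-free by Minkowski's lemma. So a nontrivial stabiliser in $\Gamma$ is generated by one involution $\sigma\equiv\tau\bmod\ell$. The trace of $\sigma$ is an integer in $[-n-1,n+1]$ congruent to $n-3$ modulo $\ell$, and therefore equals $n-3$. Thus the $(-1)$-eigenspace of $\sigma$ has dimension two. As $\sigma$ fixes a point of $\bH^n$, it is a rotation.
\end{proofof}

\section{Resolution of the singular orbits}\label{sec:res}

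The construction has three steps.
\begin{enumerate}
\item In Section~\ref{sec:normal} we find coordinates around $Z_L$ in which the flow and the isometries act linearly on the transversal, and we compute $\alpha$ in them.
\item In Section~\ref{sec:saddle} we replace the singular transversal by its minimal resolution and show that $\alpha$ extends as a contact form.
\item In Section~\ref{sec:glue} we glue these models to $\cO\setminus\Sigma$ and compute the fundamental group.
\end{enumerate}

\subsection{Normal form near an axis}\label{sec:normal}

We use the hyperboloid model in Minkowski space $\R^{n,1}$. A unit vector $v$ at a point $x$ is encoded by $a=x+v$ and $b=x-v$. This identifies $S\bH^n$ with the set of pairs of future null vectors with $\langle a,b\rangle=-2$, and
\begin{equation}\label{eq:ab}
g^t(a,b)=(e^ta,e^{-t}b),\qquad \alpha=\langle v,dx\rangle=-\tfrac12\langle b,da\rangle=\tfrac12\langle a,db\rangle .
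\end{equation}
An axis $L$ spans a subspace $\R^{n-2,1}$. For each $L$ we fix an isometry between the orthogonal complement of this subspace and $\C$, with $\langle\xi,\xi'\rangle=\re(\xi\bar\xi')$. The points of $Z_L$ are the pairs $\zeta=(a_0,b_0)$ that lie in $\R^{n-2,1}$. The restriction $\alpha_L$ of $\alpha$ to $Z_L$ is the canonical contact form of $L$. For $n=3$, $Z_L$ consists of two lines and $\alpha_L$ is the differential of the flow time.

For $(z,w)\in\C^2$ put
$$
H=zw,\qquad \lambda=w\,dz ,
$$
and define $\Psi_L(\zeta,z,w)=(a,b)$ by
\begin{equation}\label{eq:Psi}
\begin{cases}
a=a_0+|z|^2\,b_0+2z,\\[1mm]
b=|w|^2\,a_0+|1+H|^2\,b_0+2(1+H)\bar w .
\end{cases}
\end{equation}
The last term in each line lies in the summand $\C$. We let $O(2)$ act on $\C^2$ as follows: rotation by $\vartheta$ sends $(z,w)$ to $(e^{i\vartheta}z,e^{-i\vartheta}w)$, and complex conjugation sends it to $(\bar z,\bar w)$.

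\begin{lemma}\label{lem:normal}
Formula \eqref{eq:Psi} defines a real-analytic map $\Psi_L:Z_L\times\C^2\to S\bH^n$ with the following properties.
\begin{itemize}
\item[(i)] $\Psi_L(\zeta,0,0)=\zeta$, and $\Psi_L$ is a local diffeomorphism at $(\zeta,0,0)$.
\item[(ii)] $g^t\Psi_L(\zeta,z,w)=\Psi_L(g^t\zeta,e^tz,e^{-t}w)$.
\item[(iii)] If an isometry $\gamma$ of $\bH^n$ carries $L$ to an axis $L'$ and induces $k_\gamma\in O(2)$ on $\C$, then $\gamma\Psi_L(\zeta,u)=\Psi_{L'}(\gamma\zeta,k_\gamma u)$ for all $u\in\C^2$.
\item[(iv)] $\Psi_L^*\alpha=(1+2\re H)\,\alpha_L-2\re\lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
The vector $s\,a_0+s'\,b_0+2\xi$, with $\xi\in\C$, has square $4(|\xi|^2-ss')$. So $a$ and $b$ are null. Moreover
$$
\langle a,b\rangle=-2|1+H|^2-2|H|^2+4\re\big(H(1+\bar H)\big)=-2 .
$$
Both vectors are future directed, because their coefficients of $a_0$ and $b_0$ are nonnegative. Hence $(a,b)\in S\bH^n$.

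The derivative of $\Psi_L$ at $(\zeta,0,0)$ is the identity on $T_\zeta Z_L$ and sends $(z,w)$ to $(2z,2\bar w)$. It is injective, and the dimensions agree, which gives (i). Properties (ii) and (iii) follow by substitution in \eqref{eq:Psi}, since $H$ is unchanged by the flow and by rotations, and conjugation replaces it by $\bar H$.

For (iv), we have $da=da_0+|z|^2db_0+b_0\,d|z|^2+2dz$. By \eqref{eq:ab}, $\langle a_0,db_0\rangle=2\alpha_L=-\langle b_0,da_0\rangle$. Also $\langle a_0,da_0\rangle=\langle b_0,db_0\rangle=0$. Therefore
$$
\langle b,da\rangle=2|H|^2\alpha_L-2|w|^2\,d|z|^2-2|1+H|^2\alpha_L+4\re\big((1+\bar H)\,w\,dz\big).
$$
Since $4\re(\bar Hw\,dz)=2|w|^2\,d|z|^2$, this reduces to $-2(1+2\re H)\alpha_L+4\re\lambda$.
\end{proof}

Let $B_\delta$ be the open ball of radius $\delta$ around $0$ in $\C^2$.

\begin{lemma}\label{lem:tubes}
The axes of $\Gamma$ fall into finitely many $\Gamma$-orbits, and each $\Gamma_L\backslash Z_L$ is compact. There is $\ve\in(0,\frac12)$ such that the restrictions of the maps $\Psi_L$ to $Z_L\times B_{2\ve}$ are diffeomorphisms onto pairwise disjoint open sets.
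\end{lemma}

\begin{proof}
An axis that meets a compact set $A$ is the fixed set of some $\gamma\in\Gamma$ with $\gamma A\cap A\neq\emptyset$. So the family of axes is locally finite. By cocompactness there are finitely many orbits. Since the $Z_L$ are disjoint and locally finite, $\Gamma_L\backslash Z_L$ embeds as a closed subset of $\cO$, and is compact.

Any pair $(L,\zeta)$ can be moved to any other by an isometry $\gamma$ of $\bH^n$ with $k_\gamma=1$. By Lemma~\ref{lem:normal}(i) and (iii), the maps $\Psi_L$ are therefore local diffeomorphisms on $Z_L\times B_{2\ve}$ for one small $\ve$. For the same reason, the distance from $\Psi_L(\zeta,u)$ to $\zeta$ tends to zero with $u$, uniformly in $L$ and $\zeta$.

Suppose that injectivity or disjointness fails for every $\ve$. Then there are triples $(L_i,\zeta_i,u_i)\neq(L_i',\zeta_i',u_i')$ with the same image and with $u_i,u_i'\to0$. After applying elements of $\Gamma$ and passing to a subsequence, $\zeta_i$ and $\zeta_i'$ converge to one vector $\zeta$, and $L_i=L$, $L_i'=L'$ are constant. Then $\zeta\in Z_L\cap Z_{L'}$, so $L=L'$. This contradicts the injectivity of $\Psi_L$ near $(\zeta,0,0)$.
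\end{proof}

\subsection{The first integral and the resolved saddle}\label{sec:saddle}

Fix an axis $L$ and write $m=m_L$. The group $C_L$ acts trivially on $Z_L$. On $\C^2$ it acts as the group $C_m$ generated by $(z,w)\mapsto(e^{2\pi i/m}z,e^{-2\pi i/m}w)$. The invariants $z^m$, $w^m$ and the first integral $H$ identify $\C^2/C_m$ with the surface $\{\xi_1\xi_2=H^m\}\subset\C^3$, which has a singularity of type $A_{m-1}$.

We recall its minimal resolution $\beta:Y\to\C^2/C_m$; see \cite[Section 2.6]{Fulton} and \cite[Chapter III]{BHPV}. The complex surface $Y$ is covered by $m$ copies of $\C^2$, with coordinates $(z_j,w_j)$ for $0\leq j\leq m-1$, related by
$$
z_{j+1}=1/w_j,\qquad w_{j+1}=z_jw_j^2 .
$$
The map $\beta$ is given by
\begin{equation}\label{eq:beta}
z^m=z_j^{j+1}w_j^{j},\qquad w^m=z_j^{m-j-1}w_j^{m-j},\qquad H=z_jw_j .
\end{equation}
It is proper, and it is biholomorphic off $D=\beta^{-1}(0)$. Let $o_j$ be the origin of the $j$-th chart. Then $D$ is a chain of $m-1$ Riemann spheres
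$$
D_j=\{z_j=0\}\cup\{w_{j+1}=0\},\qquad 0\leq j\leq m-2,
$$
where $D_j$ has poles $o_j$ and $o_{j+1}$. For every $\delta>0$, the set $Y_\delta=\beta^{-1}(B_\delta/C_m)$ and its closure are homotopy equivalent to $D$. In particular they are simply connected, with $H_2\cong\Z^{m-1}$.

By \eqref{eq:beta}, the saddle flow $(e^tz,e^{-t}w)$ lifts to the real-analytic flow
\begin{equation}\label{eq:lift}
\psi^t(z_j,w_j)=(e^{mt}z_j,e^{-mt}w_j)
\end{equation}
on $Y$. So each $o_j$ is a hyperbolic saddle, and $D_j$ is filled with connections from $o_{j+1}$ to $o_j$. The action of $O(2)$ lifts as well. Rotation by $\vartheta$ becomes $(e^{im\vartheta}z_j,e^{-im\vartheta}w_j)$, and conjugation becomes $(\bar z_j,\bar w_j)$. This action commutes with $\psi^t$, and $C_m$ acts trivially.

\begin{prop}\label{prop:contact}
The function $H$ and the form $\lambda$ extend holomorphically to $Y$. The form
\begin{equation}\label{eq:hat}
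\hat\alpha=(1+2\re H)\,\alpha_L-2\re\lambda
\end{equation}
is a $\Gamma_L$-invariant real-analytic contact form on $Z_L\times Y_{2\ve}$. Its Reeb vector field is the generator $R$ of $g^t\times\psi^t$.
\end{prop}

\begin{proof}
For $H$ see \eqref{eq:beta}. Where $zw\neq0$ we have
\begin{equation}\label{eq:lambda}
\lambda=\frac Hm\,\frac{d(z^m)}{z^m}=\frac1m\big((j+1)\,w_j\,dz_j+j\,z_j\,dw_j\big),
\qquad d\lambda=\frac1m\,dw_j\wedge dz_j .
\end{equation}
These expressions are polynomial in every chart. So $\lambda$ extends to $Y$, and $\re d\lambda$ is a symplectic form on all of $Y$.

Off $Z_L\times D$, Lemma~\ref{lem:normal} shows that $\hat\alpha$ is $\Gamma_L$-invariant, that $\hat\alpha(R)=1$ and that $\iota_Rd\hat\alpha=0$. By continuity the same holds everywhere.

It remains to see that $d\hat\alpha$ is nondegenerate on a complement of $R$. Since $\alpha_L(R)=1$, the hyperplane $\ker\alpha_L\oplus TY$ is such a complement. On this hyperplane $d\hat\alpha$ is the direct sum of $(1+2\re H)\,d\alpha_L$ and $-2\re d\lambda$. Both are nondegenerate, since $|H|\leq\frac12(|z|^2+|w|^2)<\frac12$ on $Y_{2\ve}$.
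\end{proof}

\subsection{Gluing: proof of Theorem~\ref{thm:res}}\label{sec:glue}

Choose one axis $L$ in each $\Gamma$-orbit. By Lemmas~\ref{lem:normal} and \ref{lem:tubes}, the maps $\Psi_L$ identify a neighbourhood of $\Sigma$ in $\cO$ with the disjoint union of the spaces $\Gamma_L\backslash\big(Z_L\times(B_{2\ve}/C_m)\big)$, where $m=m_L$. The group $\Gamma_L/C_L$ acts freely and properly discontinuously on $Z_L$. Hence $\Sigma_L=\Gamma_L\backslash Z_L$ is a closed manifold, and
$$
N_L=\Gamma_L\backslash(Z_L\times Y_{2\ve})
$$
is a real-analytic fibre bundle over $\Sigma_L$ with fibre $Y_{2\ve}$. Put $E_L=\Gamma_L\backslash(Z_L\times D)$. As $O(2)$ preserves each $D_j$, the set $E_L$ is a union of $m-1$ closed submanifolds of codimension two.

The map $\Psi_L\circ(\mathrm{id}\times\beta)$ induces a continuous map $N_L\to\cO$. Its restriction to $N_L\setminus E_L$ is a real-analytic diffeomorphism onto a punctured neighbourhood of $\Sigma_L$. Let $N$ be obtained by gluing the manifolds $N_L$ to $\cO\setminus\Sigma$ along these diffeomorphisms, and let $\Pi:N\to\cO$ be the resulting map.

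The space $N$ is Hausdorff. Indeed, two distinct points either have different images in $\cO$, or lie in the same open set $N_L$. It is compact because $\cO$ and the $\Sigma_L$ are compact and $\beta$ is proper. It is connected because $\cO\setminus\Sigma$ is connected and dense in it.

By Lemma~\ref{lem:normal}(iv) and Proposition~\ref{prop:contact}, the form $\alpha$ and the forms \eqref{eq:hat} fit together to a real-analytic contact form $\hat\alpha$ on $N$. This proves (i). The identity in (ii) holds on the dense invariant set $N\setminus E$, and hence everywhere.

We turn to (iii). The space $S\bH^n$ is simply connected because $n\geq3$. Removing the closed submanifold $\bigcup_LZ_L$ of codimension four keeps it simply connected. The group $\Gamma$ acts freely on what remains, so $\pi_1(\cO\setminus\Sigma)\cong\Gamma$.

Let $N'$ be a connected component of some $N_L$, lying over a component $\Sigma'$ of $\Sigma_L$. Its fibre is simply connected, so $\pi_1(N')\cong\pi_1(\Sigma')$. The set $N'\setminus E$ is a bundle over $\Sigma'$ with the connected fibre $(B_{2\ve}\setminus\{0\})/C_m$, whose fundamental group is $C_m$. Thus $\pi_1(N'\setminus E)\to\pi_1(N')$ is onto, and its kernel is generated by the loops in one fibre.

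Such a loop lifts to a path from $\Psi_L(\zeta,u)$ to $\gamma\Psi_L(\zeta,u)$ with $\gamma\in C_L$. It therefore represents $\gamma\in\Gamma$ up to conjugacy, and every $\gamma\in C_L$ occurs. By van Kampen's theorem, attaching $N'$ divides the fundamental group by the normal closure of $C_L$. After attaching all the finitely many components we obtain $\pi_1(N)\cong\Gamma/\Gamma_\rot$. \hfill$\Box$

\section{Estimates for the resolved flow}\label{sec:est}

On the tubes $\Psi_L(Z_L\times B_\ve)$ put $\rho=(|z|^2+|w|^2)^{1/2}$, and put $\rho=\ve$ elsewhere. This function is $\Gamma$-invariant and defines a Lipschitz function on $M_0$ with zero set $\Sigma_0$.

We fix Riemannian metrics on $M_0$ and $N$. On $Z_L\times\C^2$ and $Z_L\times Y$ we use the product of an isometry-invariant metric on $Z_L$ with an $O(2)$-invariant metric on the second factor. These product metrics descend to the quotients. Over the compact set given by $|z|^2+|w|^2\leq\ve^2$ they are comparable with the metrics of $M_0$ and $N$.

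\subsection{Verifying (H1) and (H2)}

The covering $\theta$ intertwines the flows and satisfies $\theta^*\hat\alpha=\alpha$. It has constant degree, and the sets $\Sigma_0$ and $E$ have zero volume. This gives (H1).

For $\delta<\ve$, the set $\{\rho\leq\delta\}$ is a bundle of four-dimensional balls of radius $\delta$ over the compact manifold $\Sigma_0$. The density of $\mu_0$ in these coordinates is bounded, which gives (H2) for $\delta<\ve$. Enlarging $C$ covers $\delta\geq\ve$.

\subsection{Verifying (H3)}

Outside the tubes $D\theta$ is bounded by compactness. Inside a tube, $\theta$ is locally the product of the identity of $Z_L$ with the map $B_\ve\setminus\{0\}\to Y\setminus D$ induced by $\beta^{-1}$. So (H3), with $\kappa=\max_Lm_L-1$, follows from the next lemma.

\begin{lemma}
The derivative of the map $B_\ve\setminus\{0\}\to Y\setminus D$ has norm at most $C\rho^{1-m}$.
\end{lemma}

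\begin{proof}
We first show that the compact bidiscs $\{|z_j|\leq1,\ |w_j|\leq1\}$ cover $Y_\ve$. By density it suffices to treat points with $H\neq0$, and these lie in every chart. We have $|z_0|=|z|^m<1$. Let $j$ be the largest index with $|z_j|\leq1$. If $j<m-1$, then $|w_j|=1/|z_{j+1}|<1$. If $j=m-1$, then $|w_j|=|w|^m<1$.

On each bidisc the metric of $Y$ is comparable with the Euclidean one, and the monomials \eqref{eq:beta} have bounded differentials. Off $D$, regard $(z,w)$ locally as a holomorphic function of $(z_j,w_j)$. Suppose that $|z|\geq|w|$, so that $|z|\geq\rho/\sqrt2$; the other case is symmetric. The identities
$$
dz=\frac{d(z^m)}{mz^{m-1}},\qquad dw=\frac{dH-w\,dz}{z}
$$
and the inequality $m\geq2$ show that the matrix $\partial(z,w)/\partial(z_j,w_j)$ has entries $O(\rho^{1-m})$. By \eqref{eq:lambda} its determinant is $1/m$. Hence the inverse of this $2\times2$ matrix also has entries $O(\rho^{1-m})$.
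\end{proof}

\subsection{Exponents and entropy: proof of Theorem~\ref{thm:entropy}}

Let $\nu$ be an ergodic invariant probability measure. The set $E$ is invariant, so $\nu(E)$ is $0$ or $1$.

Suppose that $\nu(E)=0$. Almost every orbit returns at arbitrarily large times to a fixed compact subset of $N\setminus E$, over which $D\theta$ and its inverse are bounded. Computing the exponents along these times shows that they are those of the geodesic flow. Apart from the flow direction they are $1$ and $-1$, each with multiplicity $n-1$. In particular, $\mu$ has entropy $n-1$ by Pesin's formula.

Lift $\nu$ to an invariant measure $\nu_0$ on $M_0$ by spreading mass equally over the fibres of $\theta$. Since $\nu$ is a factor of $\nu_0$, (K2) gives $h(\nu)\leq h(\nu_0)\leq n-1$. If $h(\nu)=n-1$, then $\nu_0=\mu_0$, and so $\nu=\mu$.

Now suppose that $\nu(E_L)=1$ for some $L$. On the part of $E_L$ given by $D_j\setminus\{o_j,o_{j+1}\}$, the function $\log|w_j|$ is well defined and finite. By \eqref{eq:lift} it decreases at the constant rate $m$. By Poincar\'e recurrence this part has measure zero. So $\nu$ is carried by one of the invariant submanifolds $\Gamma_L\backslash(Z_L\times\{o_j\})$.

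On this submanifold the flow is the geodesic flow on $\Sigma_L$. Its nonzero exponents are $\pm1$, each with multiplicity $n-3$, so Ruelle's inequality on $\Sigma_L$ gives $h(\nu)\leq n-3$. The normal exponents are $\pm m$, each with multiplicity two.

This proves the statement on exponents. The statements on entropy follow from the ergodic decomposition and the variational principle.

Finally, take a nonzero vector tangent to $D_j$ at a point other than the poles. In forward time it is contracted like $e^{-mt}$, as one sees in the coordinate $w_j$. In backward time it is contracted like $e^{-m|t|}$, as one sees in the coordinate $z_{j+1}$. An Anosov flow has no nonzero vector that tends to zero in both time directions. \hfill$\Box$

\section{Identification of the five-manifolds}\label{sec:top}

In this section $\Gamma\backslash\bH^3$ is a hyperbolic orbifold $(S^3,K,m)$. There is a single orbit of axes, and we fix an axis $L$. The group $\Gamma$ is normally generated by a meridian, so $N$ is simply connected by Theorem~\ref{thm:res}(iii). Homology is taken with integer coefficients.

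\begin{prop}\label{prop:top}
The manifold $N$ is diffeomorphic to $\#_{2m-1}(S^2\times S^3)$.
\end{prop}

By (K3), this follows from Lemmas~\ref{lem:spin} and \ref{lem:homology}.

\subsection{Vanishing of $w_2$}

\begin{lemma}\label{lem:spin}
The structure group of $TN/\R R$ reduces to $SL(2,\C)$, where $R$ is the Reeb field. In particular $w_2(N)=0$.
\end{lemma}

\begin{proof}
Let $p$ and $q$ be the forward and backward endpoints of a geodesic on the Riemann sphere at infinity. The complex two-form
$$
\Omega=\frac{dp\wedge dq}{(p-q)^2}
$$
is invariant under M\"obius transformations. So it is defined on $N\setminus E$, and it annihilates $R$.

Parametrise a component of $Z_L$ as $(e^sa_*,e^{-s}b_*)$, $s\in\R$. Use the stereographic coordinate that assigns $\xi\in\C$ to the null line through $a_*+|\xi|^2b_*+2\xi$. This coordinate is either holomorphic or antiholomorphic. From \eqref{eq:Psi} we read off $p=e^{-s}z$ and $q=e^{-s}(z+1/w)$. Hence $\Omega$ or its complex conjugate equals
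$$
d(e^sw)\wedge d(e^{-s}z)=d\lambda-dH\wedge ds .
$$
By Proposition~\ref{prop:contact} this form extends across $E$. On $TY$, which is a complement of $R$, it equals $\frac1m\,dw_j\wedge dz_j$.

So at every $x\in N$ there is a real-linear isomorphism $T_xN/\R R\to\C^2$ that carries $\Omega$ to the standard complex area form. These isomorphisms form a principal $SL(2,\C)$-bundle. Since $SL(2,\C)$ is connected and simply connected, $w_2(TN/\R R)=0$. The line bundle $\R R$ is trivial, so $w_2(N)=0$.
\end{proof}

\subsection{The second homology group}

\begin{lemma}\label{lem:homology}
$H_2(N)\cong\Z^{2m-1}$.
\end{lemma}

\begin{proof}
We have $\Gamma_L=C_L\times\langle\gamma\rangle$, where $\gamma$ is a screw motion along $L$ that represents a longitude. Let $\tilde V$ be a closed metric tube around $L$, so thin that $V=\Gamma_L\backslash\tilde V$ is a solid torus around $K$ in $S^3$. Let $Q$ be the closure of $S^3\setminus V$. Composing $\Pi$ with the footpoint projection gives a map $N\to S^3$. Let $N_V$, $N_Q$ and $N_\partial$ be the preimages of $V$, $Q$ and the torus $\partial Q$.
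\medskip

\noindent{\bf The part over $V$.}
Let $\tilde N$ be the result of resolving $C_L\backslash S\bH^3|_{\tilde V}$ along $Z_L$ as in Section~\ref{sec:glue}. Then $N_V=\langle\gamma\rangle\backslash\tilde N$. Choose a one-parameter group $\gamma^s$ of screw motions along $L$ with $\gamma^1=\gamma$. It acts on $\tilde N$, by Lemma~\ref{lem:normal}(iii) and the lift of the $O(2)$-action.

Let $\Delta\subset\tilde V$ be the cross-section cut out by a plane perpendicular to $L$, and let $W\subset\tilde N$ be the part over $\Delta$. The map $(x,s)\mapsto\gamma^sx$ is a homeomorphism from $W\times\R$ to $\tilde N$. Therefore $N_V$ is homeomorphic to $W\times S^1$.

Radial parallel transport identifies $S\bH^3|_\Delta$ with $\Delta\times S^2$, and $C_L$ rotates both factors. Cutting $S^2$ along the equator gives two pieces $F_\pm$. Each is a product of two discs with a linear action of $C_L$. Its centre $v_\pm$ is the only point of $F_\pm\cap Z_L$. Let $W_\pm$ be the corresponding pieces of $W$.

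The hypersurface $F_\pm$ is transversal to $Z_L$, so $(z,w)$ are smooth equivariant coordinates on it near $v_\pm$. A small closed ball in these coordinates is convex for the linear structure of $F_\pm$. Radial projection is then an equivariant deformation retraction of $F_\pm$ onto this ball. Consequently $W_\pm$ deformation retracts onto a copy of $\overline{Y_\delta}$. Thus $H_1(W_\pm)=0$ and $H_2(W_\pm)\cong\Z^{m-1}$.

The intersection $W_+\cap W_-=C_L\backslash(\Delta\times S^1)$ is a solid torus. The Mayer--Vietoris sequence gives $H_1(W)=0$ and an exact sequence
$$
0\to\Z^{2m-2}\to H_2(W)\to\Z\to0 .
$$
By the K\"unneth formula, $H_2(N_V)\cong\Z^{2m-1}$, and the projection to $V$ induces an isomorphism $H_1(N_V)\cong H_1(V)$.
\medskip

\noindent{\bf The part over $Q$.}
The knot exterior $Q$ is parallelisable and has the homology of a circle. So $N_Q\cong Q\times S^2$, and $H_2(N_Q)\cong\Z$ is generated by the class $[S^2]$ of a fibre. The group $H_2(N_\partial)\cong\Z^2$ is generated by $[S^2]$ and the class $[\sigma]$ of the section $\sigma$ given by the outward unit normal of $\partial Q$.

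Since $\chi(Q)=0$, this normal extends to a nowhere vanishing vector field on $Q$. Hence $[\sigma]=0$ in $H_2(N_Q)$. The normal is also invariant under the screw motions. So in $N_V\cong W\times S^1$ its image is the product of a loop in $W$ with $S^1$. As $H_1(W)=0$, we have $[\sigma]=0$ in $H_2(N_V)$ as well.
\medskip

\noindent{\bf Gluing the two parts.}
Consider the exact sequence
$$
H_2(N_\partial)\to H_2(N_Q)\oplus H_2(N_V)\to H_2(N)\to H_1(N_\partial)\to H_1(N_Q)\oplus H_1(N_V).
$$
The last map is identified with $H_1(\partial Q)\to H_1(Q)\oplus H_1(V)$. This is an isomorphism, because $Q\cup V=S^3$. The image of the first map is generated by the image of $[S^2]$, whose first component generates $H_2(N_Q)\cong\Z$. Therefore $H_2(N)\cong H_2(N_V)\cong\Z^{2m-1}$.
\end{proof}

\end{document}
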